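# ULTRAFLAT POLYNOMIALS AND LITTLEWOOD'S FOURTH MOMENT PROBLEM

Claude

*Autonomous unpublished manuscript*

A polynomial of degree $n$ with coefficients of modulus one has mean square $n+1$ on the unit circle. Littlewood asked how small the excess of its fourth moment over $(n+1)^2$ can be. The smallest known order has been $n^{3/2}$, and whether the best known constant can be lowered has been an open question. Here polynomials are constructed whose modulus is $\sqrt n+O(n^{1/5+\varepsilon})$ at every point of the circle, so that the excess is $O(n^{7/5+\varepsilon})$. The uniform error improves the bound $O(n^{7/18+\varepsilon})$ of Bombieri and Bourgain. The construction moves the end effects of a chirp onto side bands by a random almost periodic modulation and then reduces them by averaging.

**1. Introduction.** This paper is concerned with how nearly constant a polynomial can be in modulus on the unit circle when its coefficients all have modulus one. Write $e(t)=e^{2\pi it}$ and call

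$$P(\theta)=\sum_{k=0}^n b_k\,e(-k\theta),\qquad |b_k|=1, \tag{1.1}$$

a *unimodular polynomial* of degree $n$. Two measures of its departure from flatness are

$$D_\infty(P)=\max_\theta\big||P(\theta)|-\sqrt{n+1}\big|,\qquad D_4(P)=\int_0^1|P|^4\,d\theta-(n+1)^2. \tag{1.2}$$

The second equals $2\sum_{s\ge1}|\sum_k b_{k+s}\overline{b_k}|^2$, the energy of the aperiodic autocorrelations. The ratio $(n+1)^2/D_4(P)$ is called the *merit factor*. We show that for every $\varepsilon>0$ and every $n$ there is a unimodular $P$ with

$$D_\infty(P)=O(n^{1/5+\varepsilon}),\qquad D_4(P)=O(n^{7/5+\varepsilon}). \tag{1.3}$$

The study of $D_4$ was begun by Littlewood [9, 10], who found the order $n^{3/2}$ for Gauss polynomials. Schmidt [14] showed that $D_4/n^{3/2}$ tends to $2/\pi$ for these, and to $4/\pi^2$ for the polynomials built from Frank sequences. He noted that no better family was known and left open whether one exists. See also Mercer [11]. By (1.3) such a family exists, and the exponent $3/2$ itself is not optimal.

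Erdős [4] conjectured that $\max|P|\ge(1+c)\sqrt n$ for some $c>0$. Kahane [6], using a random correction due to Körner [7], disproved this by obtaining $D_\infty=O(n^{1/2-1/17}\sqrt{\log n})$. An account is given by Queffélec and Saffari [12]. The best earlier bound known to us is $O(n^{7/18+\varepsilon})$, due to Bombieri and Bourgain [3]. For coefficients $\pm1$, which we do not consider, see [1]. Since $D_4\ll nD_\infty^2$, a uniform error of order $n^{1/4}$ would only recover Littlewood's order $n^{3/2}$. The point of (1.3) is that it passes this level. The optimal exponents are not determined here.

Our construction has a loose parallel in a device of Lii and Rosenblatt [8]. They use the fact that the integral of the two-frequency periodogram along a line parallel to the diagonal is the Fourier transform of the squared sequence. A periodic modulation of the amplitude thus appears on lines at fixed distances from the diagonal. They control the random error at all frequencies at once by an exponential bound on a grid together with Bernstein's inequality, a scheme that goes back to Salem and Zygmund [13].

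Here modulation serves for synthesis rather than detection. A chirp occupies the diagonal of the time–frequency square, and tapering its ends leaves a defect in its squared amplitude. We repair the defect by a rapid modulation with random phase. This puts the error on lines at chosen distances from the diagonal, and on one side of it only. The error can then be carried along the diagonal and spread thinly. What remains is bounded uniformly by the scheme of [8].

Three further ingredients are classical. The use of a chirp followed by a random correction comes from [6, 7, 9]. The Möbius image of a uniformly rotating unit vector has a prescribed mean and only positive harmonics. Finally, the averaging identity (2.16) is the one that underlies von Neumann's mean ergodic theorem.

Section 2 gives the notation, the construction and the results, the main one being Theorem 4. Section 3 has two examples that explain the cancellation and the exponent. The remaining proofs are in the Appendix.

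**2. Results.** Fix a sufficiently small $\varepsilon>0$ and let $N$ be a large even integer. Set

$$\begin{gathered}L=\log N,\quad \Lambda=N^{\varepsilon},\quad T=N^{1/2+\varepsilon},\quad X=N^{1/5+\varepsilon},\quad W=2TL^2/N,\\ \nu=N^{-1/10},\quad \rho=N^{-1/5},\quad \eta=N^{-3/10},\quad J=\lfloor N^{1/10-2\varepsilon}\rfloor .\end{gathered}\tag{2.1}$$

Constants implied by $\ll$ and $O$ may depend on $\varepsilon$ and on the order of a derivative. We write $A\preceq B$ if $|A|\ll N^{C\varepsilon}B$ with an absolute constant $C$. A function of $x$ is *negligible* on a set if it is $O_A((N+|x|)^{-A})$ there for every $A$. The *spectrum* of $f$ is the support of $\hat f(\theta)=\int f(t)e(-t\theta)\,dt$.

Let $c(t)=e(t^2/2N)$ be the chirp. Since $N$ is even, $c(N-k)=c(k)$ for integers $k$. For a Schwartz function $f$ put

$$U^sf(x)=(isN)^{-1/2}\int f(t)\,e\Big(\frac{(x-t)^2}{2sN}\Big)\,dt . \tag{2.2}$$

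This multiplies $\hat f(\omega)$ by $e(-sN\omega^2/2)$. Hence the $U^s$ form a group, and $\overline{U^sf}=U^{-s}\bar f$. Completing the square and applying Poisson summation gives

$$\begin{aligned}\widehat{cf}(\theta)&=(iN)^{1/2}e(-N\theta^2/2)\,Uf(N\theta),\\ \sum_{k\in\mathbb Z}c(k)f(k)e(-k\theta)&=\sum_{l\in\mathbb Z}\widehat{cf}(\theta+l).\end{aligned}\tag{2.3}$$

Roughly speaking, we need $|f|=1$ and $|Uf|\approx1$ on $[0,N]$.

We first taper the chirp. Let $\delta_0$ be a smooth nonincreasing function equal to $1$ on $(-\infty,2]$ and to $e^{-t}$ on $[3,\infty)$. With $\mathcal D=(iN/4\pi)\,d^2/dt^2$, set

$$\delta(t)=\delta_0(t/T),\qquad M(t)=1-\delta(t)-\delta(N-t),\qquad \tilde\delta=\sum_{0\le j<\lceil 3/\varepsilon\rceil}\frac{\mathcal D^j\delta}{j!}. \tag{2.4}$$

Lemma A.2 shows that

$$UM(x)=1-\tilde\delta(x)-\tilde\delta(N-x)+O\big(N^{-4}(1+x^2)^{-1}\big). \tag{2.5}$$

Thus $cM$ has a defect at its ends both in time and in frequency. The two tapers to be repaired are $\mu_1=1-\delta$ and $\mu_2=1-\overline{\tilde\delta}$. Both vanish for $t\le2T$.

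Next we define the modulation. Let $\zeta_2,\zeta_3,\dots$ be independent random variables with a common smooth density supported in $[0,1]$. Let $\chi_0\ge0$ be smooth and supported in $[-1,1]$, with $\sum_{i\in\mathbb Z}\chi_0(t-i)=1$. For $t\ge0$ put

$$\psi(t)=-\nu\int_t^\infty\delta,\qquad \varphi=\psi+\Lambda^{1/2}\sum_{i\ge2}\zeta_i\,\chi_0(-\psi/\Lambda-i),\qquad u=e(\varphi). \tag{2.6}$$

For $r=1,2$ define

$$B_r=\frac{\mu_r+u}{1+\bar\mu_ru},\qquad f_r=B_r-\mu_r=\sum_{k\ge1}\beta_{r,k}u^k,\qquad \beta_{r,k}=(1-|\mu_r|^2)(-\bar\mu_r)^{k-1}. \tag{2.7}$$

Then $|B_r|=1$, and $f_r$ contains only positive harmonics of $u$.

Let $\vartheta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. With $T_1=T\log(1/\eta)$, set

$$\begin{aligned}g_r(t)&=(1-\vartheta(t/X))\,\vartheta\big(1+(t-T_1)/T\big)\,f_r(t),\\ g_*(t)&=(1-\vartheta(t/X))\,\vartheta\big(t/(TL^2)\big)\,f_2(t),\end{aligned}\tag{2.8}$$

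extended by zero to $t<0$. The first theorem locates the side bands. The second bounds them, and shows that sums over $s$ exhibit square root cancellation.

THEOREM 1. *For all values of the $\zeta_i$, for $r=1,2$ and for $1\le s\le2J+2$, the function $U^sg_r$ is negligible outside*

$$[\,sN^{3/5}/8,\ sN^{9/10+\varepsilon}\,]\subset[\,N^{3/5}/8,\ N/4\,].$$

*Also, $Ug_*$ is negligible outside $[-T,N^{9/10+\varepsilon}]$.*

THEOREM 2. *With probability tending to one,*

$$\sup_x|U^sg_r(x)|\preceq \rho s^{-1/2},\qquad \sup_x\Big|\sum_{j=1}^JU^{2j+r}g_r(x)\Big|\preceq\rho \tag{2.9}$$

*for $r=1,2$ and all integers $1\le s\le 2J+2$.*

From now on we fix values of the $\zeta_i$ for which (2.9) holds.

The two ends of the chirp meet at the frequency $0\equiv1$, and they have to be joined there. Let $\sigma(x)=\operatorname{sign}(x)(1-\vartheta(2|x|))$. Define $\Phi$ on $[-2X,2X]$ by

$$\Phi(X)=\varphi(X),\qquad \Phi'(x)=\tfrac12+\sigma(x/X)\big(\varphi'(|x|)-\tfrac12\big). \tag{2.10}$$

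Then $\Phi=\varphi$ on $[X,2X]$, and $\Phi(-x)=\Phi(x)-x$. Put

$$G(x)=\overline{g_*(x)}+e(-x)\overline{g_*(-x)}+\vartheta(|x|/X)\,e(-\Phi(x)),\qquad h=c\,U^{-1}G. \tag{2.11}$$

On $[0,2X]$ we have $G=e(-\Phi)$, and on $[2X,TL^2]$ we have $G=\overline{B_2}-\bar\mu_2$. For $x\ge TL^2$, both $G$ and $\tilde\delta$ are negligible. Together with (2.5), this shows that $\Psi=UM+G$ satisfies

$$|\Psi|=1+O(N^{-4})\ \text{ on }[0,N/2],\qquad \Psi=1+O(N^{-4})\ \text{ on }[TL^2,N/2]. \tag{2.12}$$

So $h$ repairs the defect in frequency. The next statement shows that it is small in time.

COROLLARY 1. *We have $h(N-t)=h(t)$ and*

$$h(t)=h_0(t)+h_0(N-t)+h_1(t),\qquad h_0=c\,\overline{Ug_2},\qquad \sup|h_1|\preceq\eta. \tag{2.13}$$

*The spectra of $h$ and $h_1$ lie in $[-W,W]$, and $h$ is negligible outside $[-T,N+T]$. Moreover $h\preceq\rho$ everywhere, and $h(t)\preceq\eta$ for $t\le TL^2$.*

The two repairs together produce the side band $g_0=g_1-Ug_2$. To cancel its effect on the modulus, let $w_j=(J+1-j)/J$ and

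$$y=\sum_{j=1}^Jw_jU^{2j}g_0,\qquad v=g_0+y-\bar y. \tag{2.14}$$

By (2.9),

$$\sup|y|+\sup|Uv|\preceq\rho J^{1/2}\le\eta^{1/2}. \tag{2.15}$$

Since $\operatorname{Re}U\bar y=\operatorname{Re}U^{-1}y$, summation by parts gives

$$\operatorname{Re}Uv=\operatorname{Re}\Big\{Ug_0+\sum_{j=1}^Jw_j(U^{2j+1}-U^{2j-1})g_0\Big\}=\operatorname{Re}\frac1J\sum_{j=1}^JU^{2j+1}g_0 . \tag{2.16}$$

The second bound in (2.9) now yields

$$\sup|\operatorname{Re}Uv|\preceq\rho/J\preceq\eta. \tag{2.17}$$

The coefficients are as follows. *For $0\le k\le N/2$, with all functions evaluated at $k$, set*

$$z=c\,\frac{B_1-\bar y}{1-yB_1},\qquad b_k=\frac{z+h}{1+\bar hz},\qquad b_{N-k}=b_k. \tag{2.18}$$

*Let $P$ be the polynomial* (1.1) *of degree $N$ with these coefficients.* Both fractions are Möbius maps of the unit circle, so $|b_k|=1$ exactly. The next theorem says that only the linear terms of (2.18) matter.

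THEOREM 3. *For $k\in\mathbb Z$ let*

$$a_k=c(k)\{M(k)+v(k)+v(N-k)\}+h(k). \tag{2.19}$$

*Then, uniformly in $\theta$,*

$$P(\theta)-\sum_{k\in\mathbb Z}a_ke(-k\theta)\preceq N^{1/5}. \tag{2.20}$$

We can now evaluate $|P|$. Since $|P(-\theta)|=|P(\theta)|$, we may take $x=N\theta\in[0,N/2]$. Apply (2.3) to each term of (2.19).

The function $Uv$ is a linear combination, with bounded coefficients, of the $U^sg_r$ with $1\le s\le2J+2$ and their conjugates. By Theorem 1 it is negligible outside $[N^{3/5}/8,N/4]$. Hence the term $v(N-k)$ makes a negligible contribution, as do the terms $l\ne0$ arising from $v(k)$. The terms $l\ne0$ arising from $M$ are $O(N^{-3})$ in total by (2.5), and those arising from $h$ vanish. Therefore

$$|P(\theta)|-\sqrt N\,|\Psi(x)+Uv(x)|\preceq N^{1/5}. \tag{2.21}$$

For $x\le TL^2$, $Uv(x)$ is negligible and $|\Psi(x)|=1+O(N^{-4})$. For $x>TL^2$, (2.12), (2.15) and (2.17) give

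$$|\Psi+Uv|-1=\operatorname{Re}Uv+O(|Uv|^2+N^{-4})\preceq\eta .$$

As $\sqrt N\,\eta=N^{1/5}$, we conclude that $|P|-\sqrt N\preceq N^{1/5}$ everywhere. An odd degree is reached by appending one coefficient, which changes $|P|$ by at most $1$. Since $\varepsilon$ is arbitrary, we have proved the main result.

THEOREM 4. *For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that, for each $n\ge1$, some unimodular polynomial $P$ of degree $n$ satisfies*

$$\big||P(\theta)|-\sqrt{n+1}\big|\le C_\varepsilon n^{1/5+\varepsilon}\qquad\text{for all }\theta .$$

The identity $D_4(P)=\int_0^1(|P|^2-n-1)^2\,d\theta$ then answers the question of [14].

COROLLARY 2. *For every $\varepsilon>0$ and $n\ge1$ there is a unimodular polynomial of degree $n$ with $D_4(P)=O_\varepsilon(n^{7/5+\varepsilon})$. Equivalently, there are unimodular sequences of every length with merit factor $\gg_\varepsilon n^{3/5-\varepsilon}$.*

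The Sidon constant of $\{0,\dots,n\}$ is the supremum of $\sum|b_k|/\max|P|$ over all nonzero complex coefficient sequences. It is at most $\sqrt{n+1}$ by the Cauchy–Schwarz inequality, and Theorem 4 gives a lower bound.

COROLLARY 3. *The Sidon constant of $\{0,\dots,n\}$ is $\sqrt n+O_\varepsilon(n^{1/5+\varepsilon})$.*

**3. Examples.** This section illustrates the construction and is not used in the proofs.

Suppose first that the tapered chirp is repaired by independent coefficients of modulus one with means $c(k)M(k)$. The mean square of the resulting random error is $\sum_{k=0}^N(1-M(k)^2)$, which has order $T$. The error is therefore of size at least $N^{1/4}$. In our construction the error $\sqrt N\,Uv$ is not made smaller than this. It is made almost purely imaginary, so that it changes the argument of $P$ and hardly affects the modulus.

Next consider a single side band $g_0(t)=e(\omega t)$, on which $U^2$ acts as multiplication by $e(-N\omega^2)$. The average in (2.16) has modulus

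$$\frac{|\sin(\pi JN\omega^2)|}{J\,|\sin(\pi N\omega^2)|}. \tag{3.1}$$

A change of phase thus cancels the side band unless $N\omega^2$ is close to an integer. The randomization in (2.6) keeps $g_1$ and $g_2$ from concentrating at these resonances.

The exponent comes from balancing two errors. Ignore powers of $N^\varepsilon$ and regard $\nu$ as free. Each application of $U$ moves the side bands by at most about $N\nu$, so there is room for $J\approx1/\nu$ steps. Their relative size is $\rho\approx N^{-1/4}\nu^{-1/2}$. The linear error is $\rho/J\approx N^{-1/4}\nu^{1/2}$, and our bound for the quadratic error is $\rho^2J\approx N^{-1/2}\nu^{-2}$. The two agree when $\nu=N^{-1/10}$.

## APPENDIX

We use Bernstein's inequality in the following form [2, Chapter 11]: if $E$ is bounded and has spectrum in $[-V,V]$, then $\sup|E'|\le2\pi V\sup|E|$. We also use Hoeffding's inequality [5]: if $Y_i$ are independent real variables with $|Y_i|\le m_i$, then

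$$\Pr\Big[\big|\textstyle\sum(Y_i-\mathbb EY_i)\big|>\lambda\big(\sum m_i^2\big)^{1/2}\Big]\le2e^{-\lambda^2/2}.$$

LEMMA A.1. *Let $a$ be smooth with compact support, let $q$ be real and smooth, and let $\Gamma\ge1$. Suppose that on the support of $a$ we have $q'\ne0$ and, for all $j\ge0$,*

$$|a^{(j)}|\ll a_*\,(|q'|/\Gamma)^j,\qquad |q^{(j+1)}|\ll|q'|\,(|q'|/\Gamma)^j,$$

*where $a_*\ge0$ is a function. Then $\int a\,e(q)\ll_A\Gamma^{-A}\int_{\operatorname{supp}a}a_*$ for every $A$.*

PROOF. Integration by parts replaces $a$ by a constant multiple of $(a/q')'$. By Leibniz's rule this satisfies the same hypothesis with $a_*/\Gamma$ in place of $a_*$. Now iterate. □

LEMMA A.2. *Formula* (2.5) *holds. For $t\ge0$, $r=1,2$ and $j\ge0$,*

$$\varphi'=\nu\delta\,(1+O(\Lambda^{-1/2})),\qquad |\varphi^{(j+1)}|\ll\nu\delta\Big(\frac1T+\frac{\nu\delta}\Lambda\Big)^j, \tag{A.1}$$

$$|\beta_{r,k}^{(j)}|\ll\delta\,T^{-j}e^{-k\delta/4},\qquad |f_r^{(j)}|\ll1. \tag{A.2}$$

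*If $\psi$ varies by at most $\Delta\ge1$ on an interval $I\subset[0,\infty)$, then*

$$\int_I|f_r|+\sum_{k\in I\cap\mathbb Z}|f_r(k)|\ll\Delta L/\nu. \tag{A.3}$$

*In particular, the left side is $\preceq N^{1/5}$ for $I=[T_1,\infty)$.*

PROOF. Formally $U=e^{\mathcal D}$. With $K=\lceil3/\varepsilon\rceil$, Taylor's formula shows that the remainder in (2.5) is

$$\int_0^1\frac{(1-s)^{K-1}}{(K-1)!}\,U^s\mathcal D^KM\,ds .$$

The Fourier transform of $\mathcal D^KM$ is $O_A(\Lambda^{-2K}T(1+T|\omega|)^{-A})$, because $N/T^2=\Lambda^{-2}$. Differentiating the transform of $U^s\mathcal D^KM$ twice in $\omega$ costs at most a factor $N^2$ in this bound. The remainder is therefore $O(N^2\Lambda^{-2K}(1+x^2)^{-1})$, which gives (2.5).

We have $|\delta^{(j)}|\ll\delta T^{-j}$ and $\psi'=\nu\delta$, so (A.1) follows from the chain rule. Also

$$1-\mu_r=\delta\,(1+O(\Lambda^{-2})),\qquad |\mu_r|\le1-\delta/2,\qquad |\mu_r^{(j)}|\ll\delta T^{-j}\quad(j\ge1).$$

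Leibniz's rule gives $|\beta_{r,k}^{(j)}|\ll\delta T^{-j}(1+k\delta)^je^{-k\delta/2}$, and hence the first bound in (A.2). For the second, write

$$f_r=\frac{(1-|\mu_r|^2)\,u}{1+\bar\mu_ru}.$$

The denominator has modulus at least $\delta/2$. The numerator, its derivatives and the derivatives of the denominator are all $O(\delta)$.

The denominator also has modulus at least $|1+u|-O(\delta)$. Consequently

$$|f_r|\ll D:=\frac{\delta}{\delta+|1+u|}.$$

The function $\log D$ is Lipschitz with constant $O(1)$, so it is enough to bound $\int_ID$. Where $\delta\ge1/N$, take $\varphi$ as the variable of integration. By (A.1) the contribution is

$$\ll\frac1\nu\int\frac{d\varphi}{N^{-1}+|1+e(\varphi)|}\ll\frac{\Delta L}\nu .$$

Where $\delta<1/N$ we have $\varphi=\psi=o(1)$, so $D\ll\delta$ and the contribution is $O(1)$. This proves (A.3). On $[T_1,\infty)$ the variation of $\psi$ is $\nu T\eta$, and $T\eta=N^{1/5+\varepsilon}$. □

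LEMMA A.3. *Let $E$ be bounded with spectrum in $[-7W,7W]$, let $1/2\le\lambda\le10$, and let $I\subset[0,N]$ be an interval. Then, uniformly in $\theta$,*

$$\sum_{k\in I}E(k)\,e\Big(\frac{\lambda k^2}{2N}-k\theta\Big)\preceq\sqrt N\,\sup|E| .$$

PROOF. Insert a smooth partition of unity whose pieces are supported on intervals of length $2/W$. Call a piece exceptional if its support contains an endpoint of $I$, or a point of $I$ at which $\lambda t/N-\theta$ is within $\Lambda W$ of an integer. There are $O(\Lambda W^2N)\preceq1$ exceptional pieces. Each contributes $O(\sup|E|/W)=O(\sqrt N\sup|E|)$.

To any other piece meeting $I$ apply Poisson summation. The phases are $q_l(t)=\lambda t^2/2N-(\theta+l)t$, and $\Gamma_l=\min|q_l'|/W\ge\Lambda$ on the support of the piece. By Bernstein's inequality, the $j$th derivative of the amplitude is $O(W^j\sup|E|)$. Also $q_l''\ll W^2$. Lemma A.1 bounds the $l$th integral by $O(\Gamma_l^{-A}\sup|E|/W)$. The sum over $l$ and over the pieces is $O(\sup|E|)$ when $A$ is large. □

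PROOF OF THEOREM 1. The functions $g_r$ and $g_*$ have bounded derivatives of every order, by (A.2). If $|x|>N^3$, Lemma A.1 applies directly to (2.2) with $\Gamma=|x|^{1/3}$. So assume $|x|\le N^3$.

Expand $f_r$ by (2.7). The $k$th integral in (2.2) has amplitude $\beta_{r,k}$ times a cutoff, and its phase $q$ satisfies

$$q'(t)=k\varphi'(t)-\frac{x-t}{sN}.$$

We claim that this integral is $O(\Lambda^{-A}\int\delta e^{-k\delta/4})$, the last integral being over $[0,2TL^2]$, provided that

$$|q'|\gg k\nu\delta+T/N \tag{A.4}$$

on the support of the amplitude. Indeed, (A.4) implies $T^{-1}+\nu\delta/\Lambda\ll|q'|/\Lambda$. The left cutoff varies only where $\delta=1$, and there $1/X\le\nu/\Lambda$. The quadratic part of $q$ has second derivative at most $1/N\ll|q'|/T$. Thus (A.1) and (A.2) give the hypotheses of Lemma A.1 with $\Gamma=\Lambda$, and the claim follows. Since $\sum_k\delta e^{-k\delta/4}\ll1$, the sum over $k$ is then negligible.

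It remains to check (A.4) in three cases.

(i) Suppose $x\le sN^{3/5}/8=sN\nu\eta/8$. On the support of $g_r$ we have $\delta\ge\eta/e$, so $\varphi'\ge\nu\eta/3$. Hence $q'\ge k\varphi'/2$. Since $\nu\eta\ge T/N$, (A.4) holds.

(ii) Suppose $s=1$ and $x\le-T$. Then $q'\ge k\varphi'+T/N$ for all $t\ge0$. This covers $g_*$.

(iii) Suppose $x\ge sN^{9/10+\varepsilon}=sN\nu\Lambda$. Multiply the $k$th amplitude by $\vartheta(k\delta/L^2)$. By (A.2) this changes the sum over $k$ by $O(e^{-L^2/4})$ pointwise, and the derivative bounds are preserved. On the new support, $k\varphi'\ll\nu L^2$ while $(x-t)/(sN)\ge\nu\Lambda/2$. So (A.4) holds, both for $g_r$ and for $g_*$. □

PROOF OF THEOREM 2. The support of $g_r$ lies in $[0,TL]$. We first bound $\int g_rK$ for a fixed function $K$.

Divide the support into the intervals $I_i$ on which $i\le-\psi/\Lambda<i+1$. Only $i\ge2$ occur, since $-\psi\gg\nu T\eta$ there. On $I_i$ the phase $\varphi$ depends only on $\zeta_i$ and $\zeta_{i+1}$. At each point one of them has a coefficient of at least $\Lambda^{1/2}/2$. Their density is smooth, so $\mathbb Eu^k\ll_A(k\Lambda^{1/2})^{-A}$. Hence $\mathbb Eg_r$ is negligible.

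The variables $Y_i=\int_{I_i}g_rK$ with $i$ even are independent, as are those with $i$ odd. By the Cauchy–Schwarz inequality, (A.3) and $|g_r|\le2$,

$$|Y_i|^2\le\int_{I_i}|g_r|\int_{I_i}|g_r||K|^2\ll\frac{\Lambda L}\nu\int_{I_i}|K|^2 .$$

Apply Hoeffding's inequality to the real and imaginary parts of the two families. Except with probability $O(e^{-L^2/2})$,

$$\int g_rK\preceq\nu^{-1/2}\Big(\int_0^{TL}|K|^2\Big)^{1/2}. \tag{A.5}$$

For fixed $x$, let $K_s(t)=(isN)^{-1/2}e((x-t)^2/2sN)$. Then $\int_0^{TL}|K_s|^2=TL/(sN)$, and (A.5) gives the first bound in (2.9) at the point $x$.

For the second bound, Theorem 1 lets us discard the indices $s=2j+r$ with $x<sN^{3/5}/8$. If any remain, then $x\ge2TL$, and they all satisfy

$$s\le S:=\min(2J+2,\ 8xN^{-3/5}).$$

For $s\ne s'$, the phase of $K_s\overline{K_{s'}}$ has a monotone derivative of modulus at least $x|s-s'|/(2Nss')$ on $[0,TL]$. One integration by parts gives

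$$\Big|\int_0^{TL}K_s\overline{K_{s'}}\Big|\ll\frac{\sqrt{ss'}}{x\,|s-s'|}.$$

Let $K$ be the sum of the remaining $K_s$. Then

$$\int_0^{TL}|K|^2\ll\frac{TL^2}N+\frac{S^2L}x\ll\frac{TL^2}N+JLN^{-3/5}\preceq N^{-1/2}.$$

Now (A.5) gives the second bound in (2.9) at $x$.

We make these bounds uniform in the manner of [8]. Expanding the square in (2.2) gives

$$U^sg_r(x)=e\Big(\frac{x^2}{2sN}\Big)E_{r,s}(x), \tag{A.6}$$

where $E_{r,s}$ has spectrum in $[-W,W]$ and, trivially, $\sup|E_{r,s}|\le N$. By Bernstein's inequality, $(U^sg_r)'=O(N)$ on $[-N,N]$. It therefore suffices to have the bounds on a grid of mesh $N^{-3}$ in $[-N,N]$, since Theorem 1 covers all other $x$. The probability that any of these bounds fails is $O(N^5e^{-L^2/2})$. □

PROOF OF COROLLARY 1. For a smooth compactly supported function $A$, write $h_A=cU^{-1}A$. By (2.3),

$$\hat h_A(\theta)=(iN)^{1/2}e(-N\theta^2/2)\,A(N\theta).$$

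Replacing $A(x)$ by $e(-x)A(-x)$ therefore replaces $h_A(t)$ by $h_A(N-t)$. The function $G$ is invariant under this operation, so $h(N-t)=h(t)$.

Also $h_{\bar g_2}=c\,\overline{Ug_2}=h_0$. Thus (2.13) holds with $h_1=h_{G_1}$, where

$$G_1(x)=G(x)-\overline{g_2(x)}-e(-x)\overline{g_2(-x)}.$$

Both $G$ and $G_1$ are supported in $|x|\le2TL^2$, which gives the statement about spectra. The function $G_1$ is bounded and vanishes for $2X\le|x|\le T_1$. For $|x|\ge T_1$ we have $|G_1(x)|\le|f_2(|x|)|$. Lemma A.2 gives $\int|G_1|\preceq N^{1/5}$, and so $h_1\preceq N^{-1/2}N^{1/5}=\eta$ by (2.2). The two bounds for $h$ now follow from Theorems 1 and 2.

It remains to show that $h$ is negligible outside $[-T,N+T]$. For the first two terms of $G$ in (2.11), this follows from the last assertion of Theorem 1. For the third term it is enough, by symmetry, to take $t\le-T$. The phase in the integral for $U^{-1}$ is

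$$q(x)=-\Phi(x)-\frac{(t-x)^2}{2N},\qquad |x|\le2X .$$

By (2.10) and (A.1), $\Phi'\ge\nu/2$, and hence $|q'|\ge\nu/2$. Since $X=\Lambda/\nu^2$, for $j\ge1$ we have

$$|\Phi^{(j+1)}|\ll X^{-j}+\nu(\nu/\Lambda)^j\ll\nu(\nu/\Lambda)^j .$$

Lemma A.1 applies with $\Gamma=\Lambda$ when $|t|\le N^3$, and with $\Gamma=|t|^{1/3}$ otherwise. □

PROOF OF THEOREM 3. Put $b_k=0$ outside $[0,N]$. Both $a_k$ and $b_k$ are symmetric under $k\mapsto N-k$. It is therefore enough to bound $\sum(b_k-a_k)e(-k\theta)$, uniformly in $\theta$, over three ranges of $k\le N/2$. Throughout these ranges $v(N-k)$ and $h_0(N-k)$ are negligible, by Theorem 1.

*The range $k<0$.* Here $a_k-h(k)$ is negligible. Corollary 1 gives $\sum|a_k|\preceq T\eta\preceq N^{1/5}$.

*The range $0\le k\le TL^2$.* Here $y$ and $Ug_2$ are negligible, and $h\preceq\eta$. Hence

$$b_k-cB_1\preceq\eta,\qquad a_k-c(\mu_1+g_1)\preceq\eta .$$

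The difference $B_1-\mu_1-g_1=f_1-g_1$ vanishes on $[2X,T_1]$, and is at most $|f_1|$ in modulus elsewhere. By Lemma A.2,

$$\sum|b_k-a_k|\preceq T\eta+X+N^{1/5}\preceq N^{1/5}.$$

*The range $TL^2<k\le N/2$.* Here $g_1=0$, while $B_1-1$ and $M-1$ are negligible. Up to a negligible error, (2.18) becomes

$$b_k=h+(1-|h|^2)\sum_{p\ge1}(-\bar h)^{p-1}c^p\Big(\frac{1-\bar y}{1-y}\Big)^p. \tag{A.7}$$

Expand this in powers of $h,\bar h,y,\bar y$. The terms of degree at most one are

$$c+h-c^2\bar h+c(y-\bar y).$$

By (2.13), $c^2\bar h=c\,Ug_2+c^2\bar h_1$ up to a negligible error. So these terms add up to $a_k-c^2\bar h_1$. Lemma A.3 with $\lambda=2$ shows that $c^2\bar h_1$ contributes $\preceq\sqrt N\,\eta=N^{1/5}$.

We have $|h|+|y|\preceq\eta^{1/2}=N^{-3/20}$. The terms of degree at least seven therefore contribute $\preceq N\cdot N^{-21/20}$ in total.

There remain boundedly many monomials of degree between two and six. Each has the form

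$$c^p\,H\,y^{m}\,\bar y^{\,m'},\qquad 1\le p\le7,\quad m'\le p,$$

where $H$ is a monomial in $h$ and $\bar h$. By (2.14), (A.6) and (2.9),

$$y(t)=\sum_{s=2}^{2J+1}e\Big(\frac{t^2}{2sN}\Big)E_s(t),\qquad \sum_s\sup|E_s|\preceq\rho J^{1/2}\le\eta^{1/2},$$

where each $E_s$ has spectrum in $[-W,W]$. After this substitution, the monomial is a sum of terms $e(\lambda t^2/2N)E(t)$ in which $E$ has spectrum in $[-6W,6W]$ and

$$\lambda=p+\sum_{i=1}^{m}\frac1{s_i}-\sum_{i=1}^{m'}\frac1{s_i'} .$$

Every index is at least $2$, and $m'\le p$. Hence $1/2\le p/2\le\lambda\le10$. Since the degree is at least two, the sum of $\sup|E|$ over all these terms is $\preceq\eta$. By Lemma A.3 their total contribution is $\preceq\sqrt N\,\eta=N^{1/5}$. This proves (2.20). □
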